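\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\top}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\ball}{\mathbb B}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Smoothed Analysis of the Simplex Method\\ with Nearly Tight Shadow Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

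\begin{abstract}
Smoothed analysis measures the running time of an algorithm on adversarial inputs that have been perturbed by a small amount of noise. For linear programs with $d$ variables, $n$ constraints and Gaussian noise of small standard deviation $\sigma$, Bach and Huiberts (FOCS '25) gave a simplex method that takes $O(\sigma^{-1/2}d^{11/4}\ln(n)^{7/4})$ pivot steps in expectation, and they showed that the exponent of $\sigma$ is optimal. We improve their bound to
\[
O\big(\sigma^{-1/2}d^{5/4}\ln(n)^{1/2}\ln(1/\sigma)\big).
\]
For the underlying semi-random shadow size we prove lower bounds that match our upper bound within a factor $O(\ln(1/\sigma)^{3/2})$ in two regimes, one of which has $n=d^2$. We also bound the smoothed size of the shadow on a fixed plane by $O(\sigma^{-1}d^{3/2}\ln(n)^{1/2})$, where the best earlier noise dependence was $\sigma^{-3/2}$.
\end{abstract}

\section{Introduction}

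The simplex method has been in constant use for more than seventy years. It solves linear programs (LPs)
\begin{align*}
\operatorname{maximize}\quad & c^\T x \tag{Input LP}\label{input-LP}\\
\operatorname{subject~to}\quad & Ax\le b,
\end{align*}
with $A\in\R^{n\times d}$, $b\in\R^n$ and $c\in\R^d\setminus\{0\}$, by walking along edges of the feasible polyhedron. These walks are short in practice, although they can be exponentially long in the worst case \cite{KM72}. Borgwardt \cite{Bor87} proved polynomial bounds for LPs with rotationally symmetric random constraints, but such LPs lack the structure of real instances.

Spielman and Teng \cite{ST04} introduced smoothed analysis to interpolate between the worst case and the average case. An adversary picks $c$ and a matrix $(\bar A,\bar b)$ whose rows have Euclidean norm at most $1$. The data $(A,b)$ is obtained by adding independent centered Gaussian noise of standard deviation $\sigma$ to each entry of this matrix. The \emph{smoothed complexity} of a simplex method is the largest expected number of pivot steps that the adversary can force.

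The known bounds concern the \emph{shadow vertex rule}, which follows the boundary of the projection of the feasible set onto a plane. Two quantities govern its running time. The first is the \emph{fixed-plane shadow size}
\[
D(n,d,\sigma)=\max_{\bar A,\ \dim W=2}\ \E\big[\operatorname{vertices}\big(\pi_W(\{x:Ax\le\one\})\big)\big].
\]
The bound on $D$ in \cite{ST04} was improved by Deshpande and Spielman \cite{DS05}, by Vershynin \cite{Ver09}, who made the dependence on $n$ polylogarithmic, by Dadush and Huiberts \cite{DH20}, and by Huiberts, Lee and Zhang \cite{HLZ25}. The second is the \emph{semi-random shadow size} of Bach and Huiberts \cite{BH25},
\[
R(n,d,\sigma)=\max_{\bar A,\bar b,c}\ \E\big[\operatorname{vertices}\big(\pi_{\spa(c,Z)}(\{x:Ax\le b\})\big)\big],
\]
where $Z$ is an independent, spherically symmetric objective. They proved
\begin{equation}\label{eq:BH}
R(n,d,\sigma)=O\big(\sigma^{-1/2}d^{11/4}\ln(n)^{7/4}+d^3\ln(n)^2\big)
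\end{equation}
and derived a simplex method with the same leading term. To our knowledge this is the best smoothed complexity bound so far. They showed that the exponent $-1/2$ cannot be improved by any pivot rule while the dependence on $n$ stays polylogarithmic, and left the exponents of $d$ and $\ln n$ open.

\subsection{Our results}

Write
\[
B(n,d,\sigma)=\sigma^{-1/2}\,d^{5/4}\,\ln(n)^{1/4}\,\min(d,\ln n)^{1/4}\,\ln(1/\sigma).
\]
We prove that $R(n,d,\sigma)=O(B(n,d,\sigma))$ for $\sigma\le(d+\ln n)^{-1/2}$ (Theorem~\ref{thm:semi}). Our main result, Theorem~\ref{thm:main}, turns this into a simplex method whose smoothed complexity is
\[
O\Big(\sigma^{-1/2}d^{5/4}\ln(n)^{1/2}\ln(2+1/\sigma)+d^{3/2}\ln(n)\ln(d\ln n)\Big)
\]
for every $\sigma>0$. This is stronger than \eqref{eq:BH} at every noise level. Indeed, there are only $n^{O(d)}$ bases, so one may assume $\ln(1/\sigma)=O(d\ln n)$. Even at this extreme the leading term is $O(\sigma^{-1/2}d^{9/4}\ln(n)^{3/2})$.

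The same proof gives (Theorem~\ref{thm:fixed})
\[
D(n,d,\sigma)=O\big(\sigma^{-1}d^{3/2}\ln(n)^{1/2}+d^{3/2}\ln n\big),
\]
which improves on both \cite{DH20} and \cite{HLZ25}. Table~\ref{tab:history} compares the bounds.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\hline
&\textbf{Expected number of vertices}&\textbf{Model}\\\hline
\cite{Bor87}&$\Theta(d^{3/2}\ln(n)^{1/2})$&Gaussian rows, $n\to\infty$\\\hline\hline
\cite{ST04}&$O(\sigma^{-6}d^3n)$&$D$\\
\cite{DS05}&$O(\sigma^{-2}dn^2\ln n)$&$D$\\
\cite{Ver09}&$O(\sigma^{-4}d^3)$&$D$\\
\cite{DH20}&$O(\sigma^{-2}d^2\ln(n)^{1/2})$&$D$\\
\cite{HLZ25}&$O(\sigma^{-3/2}d^{13/4}\ln(n)^{5/4})$&$D$\\
Theorem~\ref{thm:fixed}&$O(\sigma^{-1}d^{3/2}\ln(n)^{1/2})$&$D$\\\hline
\cite{BH25}&$O(\sigma^{-1/2}d^{11/4}\ln(n)^{7/4})$&$R$\\
Theorem~\ref{thm:semi}&$O(\sigma^{-1/2}d^{5/4}\ln(n)^{1/2}\ln(1/\sigma))$&$R$\\
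Theorem~\ref{thm:semi}&$O(\sigma^{-1/2}d^{3/2}\ln(n)^{1/4}\ln(1/\sigma))$&$R$\\\hline\hline
\cite{BH25}&$\Omega(\sigma^{-1/2}d^{1/2}\ln(4/\sigma)^{-1/4})$&$R$, $n=\lfloor(4/\sigma)^d\rfloor$\\
Theorem~\ref{thm:lb-many}&$\Omega(\sigma^{-1/2}d^{3/2}\ln(n)^{1/4}\ln(1/\sigma)^{-1/2})$&$R$, $\sigma^{-16d}\le n\le e^{c_0/\sigma^2}$\\
Theorem~\ref{thm:lb-few}&$\Omega(\sigma^{-1/2}d^{5/4}\ln(n)^{1/2})$&$R$, $d^2\le n\le e^d$, $\sigma^2=c_0/d$\\\hline
\end{tabular}
\caption{Shadow bounds. Upper bounds show the leading term for small $\sigma$, and $c_0>0$ is an absolute constant.}\label{tab:history}
\end{table}

We complement the upper bound with two lower bounds. Theorem~\ref{thm:lb-many} determines $R(n,d,\sigma)$ within a factor $O(\ln(1/\sigma)^{3/2})$ throughout the range $\sigma^{-16d}\le n\le e^{c_0/\sigma^2}$. It also gives a lower bound on the combinatorial diameter that grows like $\ln(n)^{1/4}$. Theorem~\ref{thm:lb-few} shows that the exponent $5/4$ in Theorem~\ref{thm:semi} cannot be lowered, even at the cost of larger powers of $\ln n$ and $\ln(1/\sigma)$.

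\subsection{Related Work}

Our starting point is the framework of \cite{BH25}. From there we take the semi-random plane, the three phases of the algorithm, and the principle that large multipliers together with large slacks separate consecutive shadow vertices. Finding large multipliers by translating a random objective is an idea of Bach, Black, Huiberts and Kafer \cite{BBHK26}. Trading edge lengths against exterior angles comes from \cite{HLZ25}, and dyadic subdivisions of shadow paths appear in \cite{DH16,BH25}.

Two further ingredients have a history. Fixing the shape of a simplex of basic rows and using only the randomness in its position is a device from \cite{ST04,DH20}. Counting bases that violate exactly one constraint by deleting constraints is the idea behind the technique of Clarkson and Shor \cite{CS89} and the sampling lemma of G\"artner and Welzl \cite{GW01}.

In the plane, the order $\sigma^{-1/2}\ln(n)^{1/4}$ was established in \cite{DGGT16,HLZ25}. Our lower bounds work in Borgwardt's rotationally symmetric model \cite{Bor87}, and the first of them uses nearly round polytopes as in \cite{BDGHL22,BH25}.

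There has also been recent progress on the worst case. A strongly polynomial algorithm for LP has been announced (see \cite{LTF26}), as has a counterexample to the polynomial Hirsch conjecture (see the account in \cite{CW26}). These results do not bound the number of pivot steps on smoothed inputs, and we do not use them.

\subsection{Proof Overview}

\subsubsection{Upper bound}

The square of the leading term in \eqref{eq:BH} is a product of three factors: $\sigma^{-1}(d\ln n)^{3/2}$ for the slacks, $d^2$ for the multipliers, and $(d\ln n)^2$ for the numbers of dyadic scales of objectives and of vertex norms. We reduce all three.

\paragraph{Slack.}
We pass to the subsystem of constraints with the largest expected shadow. Deleting a further constraint cannot increase the expectation. Double counting then shows that, on average, there are at most $d$ bases violating exactly one constraint per shadow vertex. A Gaussian constraint that is often nearly tight is also often violated, so few shadow vertices have a small slack. The first factor becomes $\sigma^{-1}d\sqrt{\ln n}$.

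\paragraph{Multipliers.}
Adding $v=\sum_{i\in I}a_i$ to the objective raises every multiplier of the basis $I$ by one. We take $Z$ to be Gaussian. The cost of a translation along $v$ is then governed by $\norm v+\abs{Z^\T v}$, which can be far smaller than $\norm Z\norm v$. The second factor becomes $d^{3/2}\min(d,\ln n)^{1/2}$.

\paragraph{Separation.}
The randomness of $Z$ is of little help near the objective $c$ and at vertices of large objective value. We therefore prove a second, weaker multiplier bound, which uses only the noise and holds along the entire shadow. We regard shadow vertices as facets of a three-dimensional cone and count the facets that satisfy both bounds. Only the scales between the two bounds matter, and the third factor becomes $\ln(1/\sigma)^2$. The second multiplier bound alone gives the result for fixed planes.

\subsubsection{Lower bound}

The expected shadow on a uniformly random plane is proportional to the Gaussian surface area of the normal fan. We bound this area from below by applying the divergence theorem on every normal cone. The vector field is chosen so that its normal component on each facet has a small conditional expectation, which can be calculated explicitly. It then suffices to understand the optimal basis for a single objective.

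\section{Preliminaries}

We assume $n\ge d\ge3$. All implied constants are absolute. We write $\pi_L$ for the orthogonal projection onto a subspace $L$, $\ball$ for the Euclidean unit ball, $\one$ for the all-ones vector, and $t_+=\max(t,0)$.

\subsection{Polytopes and Cones}\label{sec:cones}

Let $a_1,\dots,a_n$ be the rows of $A$. Write $w_i=(a_i,b_i)\in\R^{d+1}$ and $P=\{x:Ax\le b\}$. Let $W\subseteq\R^d$ be a plane, by which we mean a two-dimensional linear subspace. The data is in \emph{general position} if any $d$ of the $a_i$ are linearly independent, any $d+1$ of the $w_i$ are linearly independent, and $W$ meets the span of any $d-2$ of the $a_i$ only in the origin.

A basis $I\in\binom{[n]}{d}$ is \emph{feasible} if $x^I=A_I^{-1}b_I$ lies in $P$. We abbreviate $\cone(a_I)=\cone(a_i:i\in I)$, and similarly for convex hulls and other families of vectors.

\begin{definition}
A \emph{shadow basis} is a feasible basis $I$ with $W\cap\cone(a_I)\ne\{0\}$. The set of shadow bases is denoted by $\cP$.
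\end{definition}

The following description of the shadow is standard; see \cite{Bor87,DH20}.

\begin{fact}\label{fact:shadow}
In general position, $I\mapsto\pi_W(x^I)$ is a bijection from $\cP$ to the vertices of $\pi_W(P)$. The normal cone at $\pi_W(x^I)$ is the two-dimensional sector $W\cap\cone(a_I)$. Exactly two facets of $\cone(a_I)$ meet $W\setminus\{0\}$, one for each boundary ray of this sector.
\end{fact}

Orient $W$. Every vertex of $\pi_W(P)$, with at most one exception, is followed by another vertex in counterclockwise order. This defines an injective successor map $I\mapsto I^+$ on all but at most one element of $\cP$.

We will work in the three-dimensional space $V=W\times\R\subseteq\R^{d+1}$ with the cone
\[
K=\{(y,\beta)\in V: y^\T x\le\beta\text{ for all }x\in P\}.
\]
If $\cP\ne\emptyset$, then $P$ has a simple vertex and is full-dimensional, so $K$ is a pointed three-dimensional polyhedral cone. Each $I\in\cP$ gives a facet
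\[
F_I=\{(y,y^\T x^I):y\in W\cap\cone(a_I)\}=V\cap\cone(w_I)
\]
of $K$, and $F_{I^+}$ follows $F_I$ in the cyclic order of the facets. For $p=\sum_{i\in I}\lambda_iw_i\in F_I$, we write $m_I(p)=\min_{i\in I}\lambda_i$ for its smallest multiplier.

\subsection{Probability Distributions}

\begin{definition}
A \emph{smoothed system with noise $\sigma$} has independent rows $a_i\sim\mathcal N(\bar a_i,\sigma^2\Id)$ with $\norm{\bar a_i}\le1$. In the \emph{unit model}, $b=\one$. In the \emph{perturbed model}, the $b_i\sim\mathcal N(\bar b_i,\sigma^2)$ are independent of each other and of $A$, with $\abs{\bar b_i}\le1$.
\end{definition}

Set $\omega(x)=\norm x$ in the unit model and $\omega(x)=\sqrt{1+\norm x^2}$ in the perturbed model. For fixed $x$, the slack $b_j-a_j^\T x$ is Gaussian with standard deviation $\sigma\omega(x)$. Our planes $W$ are always independent of the system, so general position holds almost surely. Likewise, a fixed $c\neq0$ almost surely lies outside the span of any $d-1$ rows of $A$. We ignore the exceptional null sets.

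Let $\varphi$ be the standard normal density and $\bar\Phi(t)=\int_t^\infty\varphi$. We use three classical facts. The third is the Gaussian isoperimetric inequality \cite{Bor75}.

\begin{fact}\label{fact:gauss}
Let $X$ be a standard Gaussian vector in $\R^k$.
\begin{enumerate}
\item[(a)] For $t\ge0$ we have $\Pr[\norm X\ge\sqrt k+t]\le e^{-t^2/2}$. Consequently, any centered Gaussian vectors $X_1,\dots,X_n\in\R^k$ with covariance at most $\Id$ satisfy $\E[\max_i\norm{X_i}^3]=O((k+\ln n)^{3/2})$.
\item[(b)] For $t\in\R$ we have $t\,\bar\Phi(t)\le\varphi(t)\le(1+t_+)\bar\Phi(t)$.
\item[(c)] If $f$ is $L$-Lipschitz and $\Pr[f(X)\ge0]=\bar\Phi(t)$, then $\Pr[f(X)\ge-Lu]\ge\bar\Phi(t-u)$ for $u\ge0$.
\end{enumerate}
\end{fact}

\section{Algorithms}\label{sec:algorithm}

We use the three-phase method of \cite{BH25}, which adapts that of \cite{Ver09}. We adjust the artificial constraints of phase 1, in the spirit of \cite{DH20}, so that they tolerate more noise. The output specification is that of \cite{BH25}. The algorithm returns an optimal feasible basis, a Farkas certificate of infeasibility, or a vector $x\ne0$ with $Ax\le0$. The last output certifies that the feasible set is unbounded if it is non-empty.

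In this section $n>d$. Let $G$ be a $d\times d$ matrix with independent standard Gaussian entries. Fix an absolute constant $C\ge1$ for which each of the following standard estimates holds with probability at least $0.99$:
\begin{equation}\label{eq:standard}
\norm G\le C\sqrt d,\qquad \norm{Gv}_\infty\le C\sqrt{\ln d},\qquad \norm\theta_\infty\le C\sqrt{\ln(d)/d}.
\end{equation}
Here $\norm G$ is the operator norm, $v$ is any fixed unit vector, and $\theta$ is a uniformly random unit vector in any fixed subspace of $\R^d$ of dimension at least $d-1$.

The algorithm is given $\sigma$. It first multiplies $(A,b)$ by a factor of at most $1$ to ensure
\[
\sigma\le\sigma_0:=\frac1{16C^3\sqrt d\,\ln n}.
\]
By Fact~\ref{fact:gauss}(a), the probability that some $\norm{a_i}$ exceeds $2$ is now at most $n^{-99d}$. In that event we run the textbook two-phase method with one artificial variable and Bland's rule. It never repeats a basis, so it adds $O(1)$ to the expected number of pivot steps. Otherwise we proceed as follows.

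\subsection{Shadow vertex method}

Given a feasible basis that is optimal for $y$, the shadow vertex method moves the objective along a segment $[y,y']$ and pivots whenever the current basis stops being optimal. It ends at an optimal basis for $y'$ or on an unbounded edge. It visits only shadow bases for $W=\spa(y,y')$, each at most once, and therefore makes at most $\abs\cP$ pivot steps. We sample one standard Gaussian vector $Z\in\R^d$ and use it in all three phases.

\subsection{Phase 1 and the first auxiliary LP}

Phase 1 maximizes $Z^\T x$ subject to $Ax\le\one$. Put
\[
u=\one/\sqrt d,\qquad \eps=\frac1{4C\sqrt{\ln d}},\qquad \bar M=4(\one u^\T+\eps\,\Id).
\]
An \emph{attempt} samples a fresh $G$ and a uniformly random orthogonal matrix $U$, and sets $M=\bar M+\sigma G$. It considers the system
\begin{equation}\label{eq:phase1}
Ax\le\one,\qquad MUx\le\one.
\end{equation}
If the $d$ artificial constraints form a feasible basis that is optimal for $U^\T u$, the attempt follows the shadow path from $U^\T u$ to $Z$. It \emph{succeeds} if this path ends on an unbounded edge, whose direction we return, or at a basis without artificial constraints, which we pass to phase 2. Attempts are repeated until one succeeds.

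\begin{lemma}\label{lem:phase1}
For almost every $Z$ and $A$ with $\max_i\norm{a_i}\le2$, an attempt succeeds with probability at least $1/4$.
\end{lemma}
\begin{proof}
The matrix $\bar M$ is symmetric with smallest eigenvalue $4\eps$, and $\bar Mu=\beta u$ for $\beta=4(\sqrt d+\eps)$. Suppose $\norm G\le C\sqrt d$. Then $\norm{\sigma G}\le\eps^2$ and $\norm{M^{-1}}\le1/\eps$. In the identities
\[
\beta M^{-1}u=u-\sigma M^{-1}Gu,\qquad \beta M^{-\T}u=u-e,\quad e:=\sigma M^{-\T}G^\T u,
\]
both error terms therefore have norm at most $\eps$. By the first identity, the artificial vertex has norm $\norm{M^{-1}\one}\le\sqrt d(1+\eps)/\beta<1/2$, so it is feasible.

For an orthogonal matrix $O$ with $Ou=u$, replacing $G$ by $OGO^\T$ preserves its law and replaces $e$ by $Oe$. Hence the component of $e$ in $u^\perp$ has a uniformly random direction. Outside a further event of probability $0.01$,
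\[
\norm e_\infty\le\eps\big(1/\sqrt d+C\sqrt{\ln(d)/d}\big)\le\frac1{2\sqrt d}.
\]
The multipliers $(MU)^{-\T}U^\T u=M^{-\T}u$ are then positive, so the shadow path is followed.

Let $x^*$ be the unique maximizer of $Z^\T x$ over $Ax\le\one$. If that LP is unbounded, let $x^*$ instead satisfy $Ax^*\le0$ and $Z^\T x^*>0$. In either case, the path ends in success whenever $MUx^*\le0$. The vector $\theta=Ux^*/\norm{x^*}$ is uniform on the sphere and independent of $G$. The density of $u^\T\theta$ is at most $\sqrt{d/(2\pi)}$, so $u^\T\theta\le-1/(2\sqrt d)$ with probability at least $0.3$. If the last two estimates of \eqref{eq:standard} hold for $\theta$ as well, then for every $i$,
\[
(M\theta)_i=4u^\T\theta+4\eps\theta_i+\sigma(G\theta)_i\le\frac{-2+1+1}{\sqrt d}=0.
\]
The success probability is thus at least $0.3-4\cdot0.01$.
\end{proof}

\subsection{Phase 2: a second auxiliary LP}

Phase 2 operates on the system
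\begin{equation}\label{eq:phase2}
Ax+(\one-b)t\le\one
\end{equation}
in the variables $(x,t)$. Its slices at $t=0$ and $t=1$ are $Ax\le\one$ and $Ax\le b$. Let $I$ be the basis from phase 1, with multipliers $\lambda=A_I^{-\T}Z$. It defines an edge of \eqref{eq:phase2} that crosses $t=0$ and is optimal for the objective $(Z,\tau)$ with $\tau=\lambda^\T(\one-b_I)$. We increase $\tau$ towards infinity and follow the shadow path. Along this path $t$ increases strictly, and every point maximizes $Z^\T x$ within its slice.

If an edge reaches $t=1$, we obtain a vertex of $P$ that is optimal for $Z$. Otherwise the path ends at the maximum $t^*<1$ of $t$. The multipliers $\mu\ge0$ at that point satisfy $\mu^\T A=0$, $\mu^\T(\one-b)=1$ and $\mu^\T\one=t^*$. Hence $\mu^\T b<0$, and we return $\mu$.

\subsection{Phase 3: the input LP}

Finally we follow the shadow path on $P$ from $Z$ to $c$. It ends at an optimal basis of \eqref{input-LP} or on an unbounded edge.

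\section{Shadow bounds}

Fix a smoothed system and an independent, possibly random, plane $W$. Throughout this section,
\begin{equation}\label{eq:parameters}
N=\E\abs\cP,\qquad \rho=1+\max_i\norm{\pi_V(w_i)},\qquad
\eta=\frac{\sigma}{252\rho^2d^2\sqrt{\ln n}},\qquad g=\frac{\sigma}{16d(1+\sqrt{2\ln n})}.
\end{equation}
The quantities $\rho$ and $\eta$ are random. Since $V$ has dimension $3$, Fact~\ref{fact:gauss}(a) gives $\E[\rho^3]=O(1)$ whenever $\sigma\le1/\sqrt{\ln n}$.

\subsection{Multipliers}

Our first multiplier bound uses only the random objective. When $W=\spa(c,Z)$, choose orthonormal coordinates $(p_1,p_2,p_3)$ on $V$ whose first axis lies in $W\times\{0\}$ and is orthogonal to $(c,0)$. Put
\[
\Gamma=1+d\,\norm Z\max_i\big(\norm{a_i}+\abs{Z^\T a_i}\big).
\]

\begin{lemma}[Multipliers from the objective]\label{lem:objective}
Let $W=\spa(c,Z)$, where $c\ne0$ is fixed and $Z$ is standard Gaussian. The expected number of $I\in\cP$ that have no nonzero $p\in F_I$ with $m_I(p)\ge\abs{p_1}/(4\Gamma)$ is at most $N/4+2$.
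\end{lemma}
\begin{proof}
Condition on $(A,b)$. At most two feasible bases have $c$ or $-c$ in $\cone(a_I)$. Let $I$ be any other feasible basis. The vector $A_I^{-\T}c$ has entries of both signs, so
\[
\mu(z)=\max_{t\in\R}\ \min_{i\in I}\big(A_I^{-\T}(z+tc)\big)_i
\]
is well defined. We have $I\in\cP$ if and only if $\mu(Z)\ge0$ or $\mu(-Z)\ge0$. Almost surely these do not both hold. If they did, $\cone(a_I)$ would contain two nonzero vectors whose sum is a multiple of $c$, which is impossible for a pointed cone containing neither $c$ nor $-c$.

For $v=\sum_{i\in I}a_i$ and $s\in\R$ we have $\mu(z+sv)=\mu(z)+s$. Condition on the component of $Z$ orthogonal to $v$. Then $\mu(Z)=(\xi-\xi_0)/\norm v$, where $\xi=Z^\T v/\norm v$ is standard Gaussian and $\xi_0$ is fixed. The function $(t-\xi_0)(1+t_+)$ is increasing for $t\ge\xi_0$. Let $\xi_1>\xi_0$ be the point where it equals $1/4$. By Fact~\ref{fact:gauss}(b),
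\[
\Pr[\xi_0\le\xi<\xi_1]\le(\xi_1-\xi_0)\big(1+(\xi_1)_+\big)\bar\Phi(\xi_0)=\tfrac14\Pr[\mu(Z)\ge0].
\]
If $\xi\ge\xi_1$, then
\[
\mu(Z)\ge\frac1{4\norm v(1+\xi_+)}\ge\frac1{4(\norm v+\abs{Z^\T v})}\ge\frac{\norm Z}{4\Gamma}.
\]
In that case take $y=Z+tc$ attaining $\mu(Z)$ and let $p=(y,y^\T x^I)$. This point has $m_I(p)=\mu(Z)$ and $\abs{p_1}\le\norm Z$, as required.

The same argument applies to $-Z$. So the probability that $I$ belongs to $\cP$ and has no suitable point is at most $\frac14\Pr[I\in\cP]$. Sum over $I$.
\end{proof}

The second bound uses only the noise. It is relative to $\norm p$, so it remains useful when $p_1$ is close to zero.

\begin{lemma}[Multipliers from the noise]\label{lem:noise}
Assume $\sigma\le1/\sqrt{\ln n}$. The expected number of $I\in\cP$ that have no nonzero $q\in F_I$ with $m_I(q)\ge\eta\norm q$ is at most $N/4+1$.
\end{lemma}
\begin{proof}
By conditioning we may take $W$ to be fixed. Fix $I$ and write
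\[
z=\frac1d\sum_{i\in I}w_i,\qquad \hat z=z-\E[z],\qquad s=\frac\sigma{\sqrt d},\qquad \tau=3\sigma\sqrt{\ln n}\le3.
\]
Since $\tau\ge s(\sqrt{d+1}+\sqrt{2d\ln n})$, Fact~\ref{fact:gauss}(a) gives $\Pr[\norm{\hat z}>\tau]\le n^{-d}$.

The centroid $z$ is independent of the differences $w_i-z$, $i\in I$. These span a $(d-1)$-dimensional subspace $L$, which in the unit model lies in $\R^d\times\{0\}$. Condition on the differences, on $\pi_{L^\perp}(z)$, and on all rows outside $I$. In both models, $\pi_L(\hat z)$ remains a centered Gaussian vector in $L$ with covariance $s^2\Id$. The conditioning determines the affine hull $z+L$ of the basic rows. Thus it also determines $x^I$, the feasibility of $I$, and the affine subspace $\Lambda=(z+L)\cap V$. We may assume that $I$ is feasible and $\Lambda\ne\emptyset$, since otherwise $I\notin\cP$.

Let $L'$ be the orthogonal complement in $L$ of the direction space of $\Lambda$. Pick $q_0\in\Lambda$ and define
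\[
\Delta_0=\conv(w_i-z:i\in I),\qquad \Delta=\pi_{L'}(\Delta_0),\qquad X=\pi_{L'}(q_0-z).
\]
The convex set $\Delta$ is fixed and contains the origin. The vector $X$ is Gaussian in $L'$ with covariance $s^2\Id$ and some mean $\nu$, and $\norm{X-\nu}\le\norm{\hat z}$. For $0\le\eps<1$, we have $X\in(1-\eps)\Delta$ if and only if $z+(1-\eps)\Delta_0$ meets $V$. In particular, $I\in\cP$ if and only if $X\in\Delta$.

Define the fixed quantities
\[
r=5+\max_{i\in I}\norm{\pi_V(w_i-z)},\qquad \eps=\frac{s^2}{12r\tau},\qquad
S=\{x\in\Delta:\norm{x-\nu}\le\tau,\ \norm x\le r\}.
\]
We claim that $X\in\Delta$ and $\norm{\hat z}\le\tau$ together imply $X\in S$. Indeed, take $u\in\Delta_0$ with $z+u\in V$. Then $X=\pi_{L'}(u)$ and $\pi_{V^\perp}(u)=-\pi_{V^\perp}(z)$. As $\norm z\le\sqrt2+\tau\le5$, we get $\norm X\le\norm{\pi_V(u)}+\norm z\le r$.

Now compare the density of $X$ at $x\in S$ with its density at $(1-\eps)x$. This gives
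\[
\Pr[X\in(1-\eps)S]\ge(1-\eps)^d\exp\Big(-\frac{\eps r\tau}{s^2}-\frac{\eps^2r^2}{2s^2}\Big)\Pr[X\in S]\ge\frac34\Pr[X\in S],
\]
because $\sigma\le\tau\le r$ makes each of $d\eps$, $\eps r\tau/s^2$ and $\eps^2r^2/(2s^2)$ at most $1/12$. Therefore
\begin{equation}\label{eq:shell}
\Pr[X\in\Delta\setminus(1-\eps)\Delta]\le\tfrac14\Pr[X\in\Delta]+\Pr[\norm{\hat z}>\tau].
\end{equation}

If $X\in(1-\eps)\Delta$, take a point $q\in V\cap(z+(1-\eps)\Delta_0)$. It is a convex combination of the $w_i$, $i\in I$, with all coefficients at least $\eps/d$. We have $0<\norm q\le\rho$ and $r\le7\rho$, so
\[
m_I(q)\ge\frac\eps d=\frac{\sigma}{36rd^2\sqrt{\ln n}}\ge\eta\norm q.
\]
To finish, remove the conditioning in \eqref{eq:shell} and sum over the at most $n^d$ bases.
\end{proof}

\subsection{Slack}

\begin{definition}
A basis $I$ has \emph{large slacks} if $b_j-a_j^\T x^I\ge g\,\omega(x^I)$ for all $j\notin I$. Let $\cP_j$ be the set of shadow bases of the system with constraint $j$ deleted. The smoothed system is \emph{extremal} if $\E\abs{\cP_j}\le N$ for every $j\in[n]$.
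\end{definition}

Extremality is a property of the distribution, not of an outcome. It can be arranged by deleting a deterministic set of constraints, which does not affect the independence of the remaining rows.

\begin{lemma}[Large slacks]\label{lem:slack}
In an extremal system, the expected number of shadow bases without large slacks is at most $N/4$.
\end{lemma}
\begin{proof}
Let $Y_j$ be the number of $I\in\cP_j$ for which $x^I$ violates constraint $j$. The other elements of $\cP_j$ are exactly the elements of $\cP$ that do not contain $j$. Every element of $\cP$ omits $n-d$ indices, so
\begin{equation}\label{eq:violators}
\sum_{j=1}^n\E[Y_j]=\sum_{j=1}^n\E\abs{\cP_j}-(n-d)N\le dN.
\end{equation}

Put $t_n=\sqrt{2\ln n}$. For every $s\in\R$ we have $\varphi(s)\le(1+t_n)\bar\Phi(s)+1/n$. This is Fact~\ref{fact:gauss}(b) for $s\le t_n$, and it follows from $\varphi(t_n)\le1/n$ for $s>t_n$. For any $t\in\R$, the Gaussian measure $\alpha$ of the interval $[t-g/\sigma,t]$ thus satisfies $\alpha\le\frac1{16d}(\alpha+\bar\Phi(t)+1/n)$. Hence
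\begin{equation}\label{eq:interval}
\alpha\le\frac1{8d}\Big(\bar\Phi(t)+\frac1n\Big).
\end{equation}

Fix $j$ and condition on everything except $w_j$. This determines $\cP_j$. For $I\in\cP_j$, the slack of constraint $j$ at $x^I$ has the form $\sigma\omega(x^I)(t-\xi)$, with $t$ fixed and $\xi$ standard Gaussian. It is negative with probability $\bar\Phi(t)$, and it lies in $[0,g\,\omega(x^I))$ with probability $\alpha$. A shadow basis without large slacks has the latter property for some $j$. Summing \eqref{eq:interval} over $I\in\cP_j$ and over $j$, we bound the expected number of such bases by
\[
\frac1{8d}\sum_{j=1}^n\Big(\E[Y_j]+\frac{\E\abs{\cP_j}}n\Big)\le\frac{dN+N}{8d}\le\frac N4,
\]
where we used \eqref{eq:violators}.
\end{proof}

\subsection{Separation}

The next lemma is a homogeneous version of the separation inequality of \cite{BH25}.

\begin{lemma}\label{lem:separation}
Suppose $I\in\cP$ has a successor $I^+$ with large slacks. Then every $p\in F_I$ satisfies
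\[
\dist(p,\spa F_{I^+})\ge g\,m_I(p)/\rho.
\]
\end{lemma}
\begin{proof}
Write $x=x^{I^+}$ and $u=(-x,1)$. Then $u^\T w_i\ge0$ is the slack of constraint $i$ at $x$, and $u$ is orthogonal to $F_{I^+}$. Since $I\setminus I^+$ is non-empty, $u^\T p\ge m_I(p)\,g\,\omega(x)$. It remains to show that $\norm u\le\rho\,\omega(x)$.

In the perturbed model, $\norm u=\omega(x)$. In the unit model, pick a point $(y,1)\in V\cap\conv(w_{I^+})$. Then $1=y^\T x\le(\rho-1)\norm x$, and so $\norm u\le1+\norm x\le\rho\norm x$.
\end{proof}

\subsection{Counting separated facets}

What remains is a deterministic question about cones in $\R^3$.

\begin{lemma}\label{lem:counting}
Let $K\subseteq\R^3$ be a pointed three-dimensional polyhedral cone, and write $F^+$ for the facet that follows the facet $F$ in cyclic order. Let $\kappa,\zeta\in(0,1]$. Call $F$ \emph{$(\kappa,\zeta)$-separated} if it contains nonzero points $p,q$ with
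\[
\dist(p,\spa F^+)\ge\kappa\abs{p_1},\qquad \dist(q,\spa F^+)\ge\kappa\zeta\norm q.
\]
The number of $(\kappa,\zeta)$-separated facets is $O(\kappa^{-1/2}\ln(2/\zeta))$.
\end{lemma}
\begin{proof}
A segment that avoids the origin meets at most four facets of $K$. Discard the at most $48$ facets that meet an edge of the cube $[-1,1]^3$. Every other facet meets the boundary of the cube within the relative interior of one of its six squares. Fix such a square, and let $Q$ be its intersection with $K$.

A facet $F$ belonging to this square gives an edge $e$ of the convex polygon $Q$, and $F^+$ gives the next edge. Let $\ell_e$ be the length of $e$ and let $\theta_e$ be the exterior angle between $e$ and the next edge. Each point of $e$ is within distance $\ell_e\theta_e$ of the line through the next edge, and this line lies in $\spa F^+$. If $F$ is separated, we rescale $p$ and $q$ to lie on $e$ and obtain
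\begin{equation}\label{eq:product}
\ell_e\theta_e\ge\kappa\max\big(\zeta,\ \min_{p\in e}\abs{p_1}\big).
\end{equation}
The perimeter of $Q$ is at most $8$ and its exterior angles sum to $2\pi$. By the Cauchy--Schwarz inequality, $\sum_e\sqrt{\ell_e\theta_e}\le\sqrt{16\pi}$. Hence each of the two squares with $\abs{p_1}=1$ accounts for at most $\sqrt{16\pi/\kappa}$ separated facets.

Now consider one of the other four squares, and put $k=\lceil\log_2(1/\zeta)\rceil$. We subdivide both positions and directions.

Cut the square into strips along the lines $p_1=\pm2^{-j}$, $0\le j\le k$. If $\delta$ is the maximum of $\abs{p_1}$ on a strip, then $\delta\ge2^{-k}$ and the strip has width at most $2\delta$. By \eqref{eq:product}, an edge within this strip that comes from a separated facet has $\ell_e\theta_e\ge\kappa\delta/2$.

Cut the circle of unit vectors $u$ parallel to the square into arcs at the points with $u_1=\pm2^{-j}$, $0\le j\le k$. If $s$ is the maximum of $\abs{u_1}$ on an arc, then the arc has length at most $\pi s$. Moreover, either $s=2^{-k}$, or $\abs{u_1}\ge s/2$ on the whole arc.

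The \emph{turn} of an edge $e$ is the closed arc, of length $\theta_e$, from its direction to that of the next edge. Mark an edge of $Q$ if it meets one of the cutting lines or if its turn contains one of the cutting points. A line meets at most four edges and a point lies in at most two turns. So $O(k+1)$ edges are marked, and the unmarked edges form $O(k+1)$ runs of consecutive edges.

Each run lies in a single strip, and its turns lie in a single arc. Let $\delta$ and $s$ be their parameters. Summing over the run, we have
\[
\sum_e\theta_e\le\pi s,\qquad \sum_e\ell_e\le8\delta/s.
\]
If $s=2^{-k}\le\delta$, the second inequality follows from the perimeter bound. Otherwise it holds because $p_1$ changes monotonically along the run at rate at least $s/2$. Thus $\sum_e\sqrt{\ell_e\theta_e}\le\sqrt{8\pi\delta}$, and the run accounts for at most $\sqrt{16\pi/\kappa}$ separated facets. Summing over the runs and adding the marked edges proves the lemma.
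\end{proof}

\subsection{Conclusion}

\begin{theorem}[Fixed plane]\label{thm:fixed}
For a smoothed system in either model with $\sigma\le1/\sqrt{\ln n}$, and any fixed plane $W$,
\[
\E\abs\cP=O\big(\sigma^{-1}d^{3/2}\sqrt{\ln n}\big).
\]
Consequently $D(n,d,\sigma)=O(\sigma^{-1}d^{3/2}\sqrt{\ln n}+d^{3/2}\ln n)$ for every $\sigma>0$.
\end{theorem}
\begin{proof}
Among all subsets of the constraints, choose one that maximizes the expected number of shadow bases. If this maximum is positive, the subset has at least $d$ elements. Reducing $n$ preserves the hypothesis and does not increase the claimed bound. We may therefore assume that the system is extremal.

Call $I\in\cP$ \emph{good} if it has a successor with large slacks and $F_I$ contains a point $q$ as in Lemma~\ref{lem:noise}. The successor map is injective and is undefined for at most one basis. By Lemmas~\ref{lem:noise} and~\ref{lem:slack}, the expected number of shadow bases that are not good is at most $N/2+2$.

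Let $I$ be good. By Lemma~\ref{lem:separation}, the facet $F_I$ is $(\kappa,1)$-separated for $\kappa=g\eta/\rho$, with $p=q$ and in any orthonormal coordinates on $V$. By \eqref{eq:parameters} we have $\kappa^{-1}=O(\rho^3\sigma^{-2}d^3\ln n)$. We apply Lemma~\ref{lem:counting} to each outcome and take expectations:
\[
N\le N/2+2+O\big(\sigma^{-1}d^{3/2}\sqrt{\ln n}\big)\cdot\E[\rho^{3/2}].
\]
The first claim follows. For larger $\sigma$ in the unit model, multiply $A$ by $1/(\sigma\sqrt{\ln n})$, which only dilates $P$.
\end{proof}

\begin{theorem}[Semi-random plane]\label{thm:semi}
Consider a smoothed system in either model with $\sigma\le(d+\ln n)^{-1/2}$. Let $W=\spa(c,Z)$, where $c\ne0$ is fixed and $Z\neq0$ is spherically symmetric and independent of the system. Then
\[
\E\abs\cP=O\big(\sigma^{-1/2}d^{5/4}\ln(n)^{1/4}\min(d,\ln n)^{1/4}\ln(1/\sigma)\big).
\]
In particular, $R(n,d,\sigma)=O(B(n,d,\sigma))$ for these $\sigma$.
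\end{theorem}
\begin{proof}
Only the direction of $Z$ matters, so we take $Z$ to be standard Gaussian. As before, we may assume that the system is extremal. Now call $I\in\cP$ good if it has a successor with large slacks and $F_I$ contains points $p$ and $q$ as in Lemmas~\ref{lem:objective} and~\ref{lem:noise}. The expected number of shadow bases that are not good is at most $3N/4+4$.

By Lemma~\ref{lem:separation}, the facet of a good basis is $(\kappa,\eta)$-separated for $\kappa=g/(4\rho\Gamma)$. The hypothesis gives $\sigma\le1/2$ and $d^2\sqrt{\ln n}\le\sigma^{-5}$, so $\ln(2/\eta)=O(\rho\ln(1/\sigma))$. Lemma~\ref{lem:counting} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:final}
N\le16+O\big(g^{-1/2}\ln(1/\sigma)\big)\,\E[\rho^{3/2}\Gamma^{1/2}]
\le16+O\big(g^{-1/2}\ln(1/\sigma)\big)\sqrt{\E[\rho^3]\,\E[\Gamma]}.
\end{equation}

Let $\alpha=\max_i\norm{a_i}$. By Fact~\ref{fact:gauss}(a) and the hypothesis, $\E[\alpha]=O(1)$. The same fact with $k=1$, together with $\abs{Z^\T a_i}\le\alpha\norm Z$, gives
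\[
\E\big[\max_i\abs{Z^\T a_i}^2\ \big|\ A\big]=O\big(\alpha^2\min(d,\ln n)\big).
\]
Since $\E\norm Z^2=d$, another application of Cauchy--Schwarz shows that $\E[\Gamma]=O(d^{3/2}\min(d,\ln n)^{1/2})$. Substitute this and $g^{-1}=O(\sigma^{-1}d\sqrt{\ln n})$ into \eqref{eq:final}.
\end{proof}

\begin{theorem}[Smoothed complexity]\label{thm:main}
Let $n>d\ge3$ and $\sigma>0$, and put $\tilde\sigma=\min(\sigma,1/(\sqrt d\,\ln n))$. The simplex method of Section~\ref{sec:algorithm} has smoothed complexity
\[
O\big(\tilde\sigma^{-1/2}d^{5/4}\ln(n)^{1/4}\min(d,\ln n)^{1/4}\ln(1/\tilde\sigma)\big).
\]
\end{theorem}
\begin{proof}
After the initial scaling the noise is $\min(\sigma,\sigma_0)=\Theta(\tilde\sigma)$, so we may assume $\sigma\le\sigma_0$.

Given $A$ and $Z$, the attempts of phase 1 are independent and identically distributed. By Lemma~\ref{lem:phase1} and Wald's identity, their expected total number of pivot steps is at most four times the expected number of shadow bases of \eqref{eq:phase1} for the plane $\spa(U^\T u,Z)$. Given $U$, the $n+d$ rows of this system are independent Gaussian vectors with covariance $\sigma^2\Id$ and means of norm at most $5$. Dividing the matrix by $5$ dilates the polyhedron and produces a smoothed system in the unit model with noise $\sigma/5$.

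In the same way, \eqref{eq:phase2} becomes a smoothed system in the unit model with dimension $d+1$ and noise $\sigma/3$. The plane of phase 2 is spanned by $(Z,0)$ and the last standard basis vector. It does not change if we replace $(Z,0)$ by a standard Gaussian vector $(Z,Z_{d+1})$, so it is semi-random. Phase 3 uses the perturbed model and the plane $\spa(c,Z)$.

Theorem~\ref{thm:semi} applies in all three cases and bounds each contribution by $O(B(n,d,\sigma))$.
\end{proof}

\section{Lower bound}

In this section $P=\{x:p_i^\T x\le1\text{ for all }i\in[n]\}$, where $p_1,\dots,p_n\in\R^d$ are independent and have the same rotationally invariant density. The expectation $\E\abs\cP$ is then the same for every plane that is independent of the data. For a basis $I$, let $o_I=x^I/\norm{x^I}^2$. This is the point closest to the origin in the affine hull of the $p_i$, $i\in I$.

\begin{lemma}\label{lem:divergence}
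Suppose $\norm{p_i}\le r_1$ almost surely. Let $0\le r_0<r_1$ and $r=\sqrt{r_1^2-r_0^2}$. Let $Y$ be an independent standard Gaussian objective, and let $\mathcal E$ be the event that $Y$ has an optimal feasible basis $I$ with $\norm{o_I}\ge r_0$. Then
\[
\E\abs\cP\ge\frac{2\sqrt{d-1}}r\ \E\Big[1[\mathcal E]\cdot Y^\T\Big(\sum_{i\in I}p_i-o_I\Big)\Big].
\]
\end{lemma}
\begin{proof}
Take $W$ to be uniformly random. For $i\in I$, consider the facet of $\cone(p_I)$ opposite to $p_i$. Let $\nu_{I,i}$ be its inner unit normal, and let $\gamma_{I,i}$ be its standard Gaussian measure within its linear span. The plane $W$ meets that span in a uniformly random line, so it contains a nonzero point of the facet with probability $2\gamma_{I,i}$. Fact~\ref{fact:shadow} gives
\begin{equation}\label{eq:crofton}
\E\abs\cP=\E\sum_{I\text{ feasible}}\ \sum_{i\in I}\gamma_{I,i}.
\end{equation}

Let $\varphi_d$ be the density of $Y$ and put $v=\sum_{i\in I}p_i-o_I$. The divergence of $\varphi_d(y)v$ is $-(y^\T v)\varphi_d(y)$, and $\nu_{I,i}^\T v=\nu_{I,i}^\T(p_i-o_I)$. Applying the divergence theorem on each $\cone(p_I)$ and summing, we find that the expectation in the lemma equals
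\begin{equation}\label{eq:flux}
\frac1{\sqrt{2\pi}}\ \E\sum_{\substack{I\text{ feasible}\\ \norm{o_I}\ge r_0}}\ \sum_{i\in I}\gamma_{I,i}\,\nu_{I,i}^\T(p_i-o_I).
\end{equation}

Fix $I$ and $i\in I$, and condition on all $p_j$ with $j\ne i$. This determines $\gamma_{I,i}$. The equations $p_j^\T x=1$, $j\in I\setminus\{i\}$, define a line $x_0+\R\nu$ with $\norm\nu=1$, and $\nu_{I,i}=\operatorname{sign}(\nu^\T p_i)\,\nu$. We have $x^I=x_0+T(p_i)\nu$, where
\[
T(p)=\frac{1-p^\T x_0}{p^\T\nu},\qquad \nabla T(p)=-\frac{x_0+T(p)\nu}{p^\T\nu}.
\]
Condition further on $x=x^I$, which determines $o_I$ and the feasibility of $I$. By the coarea formula, the conditional density of $p_i$ on the hyperplane $\{p:p^\T x=1\}$ is proportional to its original density times $\abs{\nu^\T p}$.

Write $p_i=o_I+s\theta$ with $s\geq0$ and $\theta$ a unit vector in $x^\perp$, and condition on $s$ as well. By rotational invariance, $\theta$ has density proportional to $\abs{\nu^\T o_I+s\nu^\T\theta}$ on the unit sphere of $x^\perp$. Let $\E_\theta$ denote the uniform average over that sphere. Using the symmetry $\theta\mapsto-\theta$ in both the numerator and the denominator, the conditional expectation of $\nu_{I,i}^\T(p_i-o_I)$ is
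\[
\frac{\E_\theta[(\nu^\T o_I+s\nu^\T\theta)\,s\nu^\T\theta]}{\E_\theta\abs{\nu^\T o_I+s\nu^\T\theta}}
\le s\,\frac{\E_\theta[(\nu^\T\theta)^2]}{\E_\theta\abs{\nu^\T\theta}}
\le s\sqrt{\frac{\pi}{2(d-1)}}.
\]
The last step holds because a coordinate of a uniform unit vector in $\R^k$ has second moment $1/k$ and first absolute moment at least $\sqrt{2/(\pi k)}$. When $\norm{o_I}\ge r_0$ we have $s\le r$. Comparing \eqref{eq:flux} with \eqref{eq:crofton} term by term finishes the proof.
\end{proof}

We first apply the lemma to polytopes that are close to a ball.

\begin{theorem}\label{thm:lb-many}
For a sufficiently small absolute constant $c_0>0$ the following holds. If $16d\ln(1/\sigma)\le\ln n\le c_0\sigma^{-2}$, then
\[
R(n,d,\sigma)=\Omega\big(\sigma^{-1/2}d^{3/2}\ln(n)^{1/4}\ln(1/\sigma)^{-1/2}\big).
\]
Moreover, there are data $(\bar A,\bar b)$ with rows of norm at most $1$ such that, with probability at least $1/4$, the perturbed feasible set is a polytope in which the maximizing and minimizing vertices of every nonzero objective are at graph distance
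\[
\Omega\big(\sigma^{-1/2}d^{1/2}\ln(n)^{1/4}\ln(1/\sigma)^{-1/2}\big).
\]
\end{theorem}
\begin{proof}
The hypothesis makes $\sigma\le\sqrt{c_0}$ small and $n$ large. We choose the rows $(\bar a_i,\bar b_i)=(\theta_i/2,1/2)$ with independent uniform unit vectors $\theta_i$. By averaging, it suffices to prove each claim for this random choice. After doubling, a perturbed row has the form $(a,b)=(\theta,1)+2\sigma\xi$ with $\xi$ standard Gaussian in $\R^{d+1}$.

\emph{The outer radius.} With probability at least $1-n^{-2}$ we have $\norm\xi\le3\sqrt{\ln n}$, and then $\norm a$ and $b$ both lie in $[3/4,5/4]$. By continuity, there is $r_1\in[1/2,2]$ such that $f=\norm a-r_1b$ satisfies $\Pr[f\ge0]=1/(2n)$. Condition every row on $f<0$. This event has probability at least $1/2$ and implies that all $b_i$ are positive. Under the conditioning, the points $p_i=a_i/b_i$ are independent, have the same rotationally invariant density, and have norm at most $r_1$.

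\emph{The inner radius.} Put
\[
u=\frac{8d\ln(1/\sigma)}{\sqrt{\ln n}}\le\frac{\sqrt{\ln n}}2,\qquad h=\sigma u.
\]
The hypothesis gives $\sigma^2\le h\le\sqrt{c_0}/2$. Define $t_0$ by $\bar\Phi(t_0)=1/(2n)$. Since $n$ is large, $t_0\ge\sqrt{\ln n}$. For fixed $\theta$, the function $f$ is $6\sigma$-Lipschitz in $\xi$, and its law does not depend on $\theta$. Before the conditioning, parts (c) and (b) of Fact~\ref{fact:gauss} give
\[
\Pr[f\ge-6h]\ge\bar\Phi(t_0-u)\ge e^{u\sqrt{\ln n}/2}\,\bar\Phi(t_0)=\frac{\sigma^{-4d}}{2n}.
\]
Each of the events $f\ge0$ and $b<1/2$ has probability at most $1/(2n)$. So after the conditioning, each $p_i$ has norm at least $r_1-12h$ with probability at least $\sigma^{-4d}/(4n)$. Call such a point \emph{long}.

Cover the unit sphere by at most $(3/\sigma)^d\le\sigma^{-2d}$ caps of Euclidean radius $\sigma$. Each cap has normalized measure at least $\sigma^{2d}$. The direction of $p_i$ is uniform and independent of its norm. Thus the probability that some cap contains the direction of no long point is at most $\sigma^{-2d}\exp(-\sigma^{-2d}/4)\le1/2$. Outside this event, every unit vector $v$ satisfies
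\[
\max_iv^\T p_i\ge(r_1-12h)(1-2\sigma^2)\ge r_1-16h=:r_0.
\]
Hence $P\subseteq r_0^{-1}\ball$ with conditional probability at least $1/2$, and in that case every feasible basis has $\norm{o_I}\ge r_0$. For small $c_0$ we have $r_0\ge1/4$ and $r=\sqrt{r_1^2-r_0^2}\le8\sqrt h\le r_0/10$.

\emph{The shadow.} On the event $\mathcal E$ of Lemma~\ref{lem:divergence}, every point of $\conv(p_I)$ is within distance $r$ of $o_I$. One such point is a positive multiple of $Y$, and it has norm at least $r_0$. It follows that
\[
Y^\T\Big(\sum_{i\in I}p_i-o_I\Big)\ge\norm Y\big((d-1)r_0-(2d+1)r\big)\ge\frac{d\,r_0}3\norm Y.
\]
The event $P\subseteq r_0^{-1}\ball$ implies $\mathcal E$ and is independent of $Y$. As $\E\norm Y=\Omega(\sqrt d)$, Lemma~\ref{lem:divergence} gives $\E\abs\cP=\Omega(d^2/\sqrt h)$. Removing the conditioning costs at most a factor $2$, which proves the first claim.

\emph{The diameter.} Here we argue as in \cite{BDGHL22,BH25}. Suppose $P\subseteq r_0^{-1}\ball$. Two bases at graph distance at most $d-1$ share a constraint, so their points $o_I$ are within distance $2r$. For optimal bases of opposite objectives, these points are at distance at least $2r_0-2r$. A path of length $k$ between such bases thus satisfies $\lceil k/(d-1)\rceil\ge r_0/r-1$. Therefore $k=\Omega(d/\sqrt h)$.
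\end{proof}

For $n=\lceil\sigma^{-16d}\rceil$, when this is in the permitted range, the diameter bound is $\Omega(\sigma^{-1/2}d^{3/4}\ln(1/\sigma)^{-1/4})$. This exceeds the bound of \cite{BH25} by a factor $d^{1/4}$, although theirs holds with high probability and for smaller $n$.

Our second lower bound needs only polynomially many constraints. It is a non-asymptotic counterpart of Borgwardt's lower bound for Gaussian rows \cite{Bor87}.

\begin{theorem}\label{thm:lb-few}
Let $d$ be sufficiently large. If $d^2\le n\le e^d$ and $\ln n\le c_0\sigma^{-2}$, then $R(n,d,\sigma)=\Omega(d^{3/2}\sqrt{\ln n})$. For $\sigma=\sqrt{c_0/d}$ this equals $\Omega(\sigma^{-1/2}d^{5/4}\sqrt{\ln n})$.
\end{theorem}
\begin{proof}
Take $\bar A=0$ and $\bar b=\one$, and write $a_i=\sigma\xi_i$. Condition every row on $\norm{\xi_i}\le3\sqrt d$ and $b_i\in[1/2,2]$. A given row violates this with probability at most $2n^{-2}$, so the conditioning costs at most a factor $2$. Up to a dilation, the feasible set is defined by the points $p_i=\xi_i/b_i$. Apply Lemma~\ref{lem:divergence} with $r_1=6\sqrt d$ and $r_0=0$, and put $\beta=\sqrt{\ln n}$. By rotational invariance, it suffices to show for a fixed unit objective $y$ with optimal basis $I$ that
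\begin{equation}\label{eq:goal}
\E\Big[\sum_{i\in I}y^\T p_i-y^\T o_I\Big]=\Omega(d\beta).
\end{equation}
If there is no optimal basis, we read $I$ as empty and $o_I$ as zero.

Let $\mathcal G$ be the event that $y^\T p_j\le4\beta$ for all $j$, and that every halfspace $\{p:v^\T p\ge\beta/4\}$ with $\norm v=1$ contains at least two of the points. The first requirement fails with probability at most $2n\bar\Phi(2\beta)\le1/n$. For the second, take a $(1/r_1)$-net of the unit sphere with at most $(3r_1)^d$ elements. It suffices that $v^\T p_j\ge\beta/4+1$ holds for two indices $j$ whenever $v$ is in the net. Each index has this property with probability at least $\bar\Phi(\beta/2+2)-2n^{-2}\ge n^{-1/4}$. Since $n\ge d^2$ and $d$ is large,
\[
\Pr[\neg\mathcal G]\le\frac1n+(3r_1)^d\,n\exp\big(-(n-1)n^{-1/4}\big)\le\frac2n.
\]

Let $P_i$ be the feasible set with constraint $i$ deleted. Let $\mathcal G_i$ be the event that $P_i\subseteq(4/\beta)\ball$ and $y^\T p_j\le4\beta$ for all $j\ne i$. This event contains $\mathcal G$ and does not depend on $p_i$. Condition on the points $p_j$, $j\ne i$, and assume that $\mathcal G_i$ holds. The maximizer $x$ of $y$ over $P_i$ satisfies $\norm x\le4/\beta$. It also satisfies $y^\T x\ge1/(4\beta)$, because $y/(4\beta)\in P_i$. Almost surely, $i\in I$ if and only if $p_i^\T x>1$. The law of $p_i$ is invariant under negating its component orthogonal to $x$, so
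\[
\E\big[y^\T p_i\cdot1[i\in I]\big]=\frac{y^\T x}{\norm x^2}\,\E\big[p_i^\T x\cdot1[i\in I]\big]\ge\frac\beta{64}\Pr[i\in I].
\]
Removing this conditioning and summing over $i$ gives
\[
\E\Big[\sum_{i\in I}1[\mathcal G_i]\,y^\T p_i\Big]\ge\frac{d\beta}{64}\Pr[\mathcal G].
\]
The terms with $\neg\mathcal G_i$ contribute at least $-dr_1\Pr[\neg\mathcal G]$.

Finally, $\conv(p_I)$ contains a positive multiple $q$ of $y$, so $y^\T o_I\le\norm{o_I}\le\norm q\le\max_jy^\T p_j$. This is at most $4\beta$ on $\mathcal G$ and at most $r_1$ always. The left-hand side of \eqref{eq:goal} is therefore at least
\[
\frac{d\beta}{64}\Big(1-\frac2n\Big)-4\beta-\frac{2(d+1)r_1}n=\Omega(d\beta).\qedhere
\]
\end{proof}

\section{Discussion}

We have lowered the exponent of $d$ in the smoothed complexity of the simplex method from $11/4$ to $5/4$, and the exponent of $\ln n$ from $7/4$ to $1/2$, at the cost of a factor $\ln(1/\sigma)$. In the regimes of Theorems~\ref{thm:lb-many} and~\ref{thm:lb-few}, the semi-random shadow size is now known up to a power of $\ln(1/\sigma)$. We do not know the correct power.

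Bach and Huiberts asked for bounds that approach the average case as the noise grows. For $\sigma\ge(d+\ln n)^{-1/2}$, scaling the data and applying Theorem~\ref{thm:semi} gives $O(d^{3/2}\sqrt{\ln n}\,\ln(d+\ln n))$ in both models. This is within a factor $\ln(d+\ln n)$ of Borgwardt's asymptotic value.

Three larger gaps remain. First, for polynomially many constraints, our lower bound matches the upper bound only when $\sigma$ is close to $d^{-1/2}$. A smaller exponent of $d$ is still possible when $n$ is polynomial and $\sigma$ is much smaller. Second, the exponent of $1/\sigma$ in $D(n,d,\sigma)$ lies between $1/2$, by \cite{HLZ25}, and $1$, by Theorem~\ref{thm:fixed}. The experiments in \cite{HLZ25} suggest that it is at least $3/4$. Third, our lower bounds for the shadow and for the diameter differ by a factor $d$. Our results therefore leave open whether another pivot rule has a better dependence on the dimension.

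\end{document}
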